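\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}\newcommand{\z}{\mathfrak z}
\newcommand{\C}{\mathbb C}\newcommand{\Sc}{\mathcal S}\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\Irr}{Irr}

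\begin{document}

\title{The smooth dual of a $p$-adic algebraic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any linear algebraic group over a $p$-adic field. We classify its irreducible smooth representations in terms of coadjoint orbits of unipotent type and representations of two-fold covers of reductive groups. Neither admissibility nor unitarity is assumed, and the coefficients may lie in any algebraically closed field of characteristic different from $p$. We also extend to $G$ the derivatives and the finite filtration which Bernstein and Zelevinsky constructed for the mirabolic group. As consequences, an irreducible complex representation of $G$ is determined by its annihilator in the Hecke algebra, and the unitary dual of $G$ is a subset of its smooth dual. For the unit group of a finite dimensional algebra, only the groups $\GL_m(D)$ enter the classification.
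\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-reductive groups occur throughout the representation theory of reductive groups over a $p$-adic field $F$, as parabolic subgroups, as stabilizers of vectors, and as centralizers of nilpotent elements. The best understood example is the mirabolic group $P_n=\GL_{n-1}(F)\ltimes F^{n-1}$. For it, Bernstein and Zelevinsky proved that
$$\Irr(P_n)=\coprod_{k=1}^{n}\Irr(\GL_{n-k}(F)),$$
and that every smooth representation has a filtration with $n$ steps which are described by its derivatives, cf. [BZ]. (Here $\Irr$ denotes the set of classes of irreducible smooth representations. Those of $P_n$ are in general not admissible.) One would like such a theory for every linear algebraic group.

For \emph{unitary} representations, the classification was carried out by Duflo in 1982, cf. [Du], by means of Mackey theory. For smooth representations, the results we know of concern special classes of groups. Unipotent groups were studied by van Dijk [vD], and Kirillov's classification of their smooth dual is proved by Matringe [Ma]; see also the recent paper of Maktouf [Mk]. Boyarchenko [Bo] treats the groups $1+J$ for $J$ a nilpotent algebra, and Andr\'e and Dias [AD] treat the unit groups of split basic algebras. Clifford theory for one abelian normal subgroup is found in the work of Rodier [Ro], and, for a semi-direct product with a vector group, in \S 3 of the paper of Dijols and Prasad [DP].

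In this paper we treat an arbitrary linear algebraic group $G$ over $F$. Let $f$ be a linear form on the Lie algebra of $G$ which is of unipotent type in the sense of Duflo, and let $R_f$ be a Levi subgroup of its stabilizer. We attach to $f$ a subgroup $B_f=R_f\ltimes U_f$ of $G$, a two-fold cover $\widetilde R_f$ of $R_f$, and a Weil representation $\omega_f$ of $\widetilde R_f\ltimes U_f$. We prove in Theorem \ref{main} that $(f,\tau)\mapsto\ind_{B_f}^G(\tau\otimes\omega_f)$ is a bijection
$$\coprod_{f}\Irr_{\rm genuine}(\widetilde R_f)\longrightarrow \Irr(G),$$
where $f$ runs over representatives of the coadjoint orbits of unipotent type. This holds for complex and for $\ell$-modular representations, $\ell\neq p$.

The inverse bijection comes from exact functors $D_f$, which for $P_n$ are the usual derivatives. We show that $D_f$ is the twisted Jacquet functor for any polarization of $f$ (Theorem \ref{pol}). There are usually infinitely many orbits of unipotent type. Nevertheless every smooth representation has a \emph{finite} functorial filtration whose successive quotients are described by its derivatives (Theorem \ref{filt}). This applies in particular to the restriction of a representation of a reductive group to any algebraic subgroup.

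Over $\C$, we prove that in every irreducible representation some Hecke operator has rank one. This takes the place of admissibility in questions about annihilators, contragredients and unitary completions (Theorem \ref{unit}). Finally, for the unit group of a finite dimensional algebra, such as $\GL_n(F[t]/t^k)$ or a parabolic subgroup of $\GL_n(F)$, we show that the covers can be dispensed with (Theorem \ref{alg}).

The parameters, and the plan of descending through stabilizers until a Heisenberg group is reached, are those of the unitary theory of Mackey, Kirillov and Duflo. Spectral measures are replaced here by the sheaves of [BZ]. As in [Du], the representations of reductive groups and of their covers are regarded as given.

\section{Notation}

Let $F$ be a finite extension of $\mathbb Q_p$, let $C$ be an algebraically closed field of characteristic different from $p$, and fix a non-trivial smooth character $\psi:F\to C^\times$. Representations are smooth and over $C$ unless we say otherwise. By $\ind$ we mean compact induction without normalization.

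Algebraic groups are linear, defined over $F$, and possibly disconnected. We use one letter for a group and for its $F$-points, and the corresponding gothic letter for its Lie algebra. A \emph{unipotent subalgebra} is the Lie algebra of a unipotent subgroup. By Mostow's theorem [Mo], a group $H$ with unipotent radical $U$ can be written as $R\ltimes U$, and any two such \emph{Levi subgroups} $R$ are conjugate.

We fix an embedding of $G$ in a general linear group. For an algebraic subgroup $H$ of $G$, the radical of the form $\tr(XY)$ on $\h$ is $\fu$, and it contains every ideal of $\h$ made up of nilpotent matrices.

For $f\in\h^*$, let $H(f)$ be its stabilizer in $H$. For a subspace $\mathfrak v\subset\h$, put
$$\mathfrak v^f=\{X\in\h\mid f([X,\mathfrak v])=0\},$$
so that $\h(f)=\h^f$. If $N$ is unipotent and $f$ vanishes on $[\n,\n]$, then $\psi_f(\exp X)=\psi(f(X))$ is a character of $N$. We write $V_{N,f}$ for the corresponding twisted Jacquet module of a representation $V$. It is an exact functor of $V$.

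An $l$-space is a locally compact totally disconnected Hausdorff space $X$, and $\Sc(X)$ is its algebra of locally constant functions of compact support. We will use the following facts from [BZ]. The proofs of the first two do not depend on the coefficient field.

\begin{enumerate}
\item[(S1)] The functor $\Gamma_c$ of compactly supported sections identifies sheaves of vector spaces on $X$ with non-degenerate $\Sc(X)$-modules. For $O\subset X$ open, $\Gamma_c(O,\cF)$ is a submodule of $\Gamma_c(X,\cF)$ with quotient $\Gamma_c(X-O,\cF)$.
\item[(S2)] If $H$ acts transitively on $X$ and $x\in X$, then $X=H/H_x$ topologically. The functor $\cF\mapsto\cF_x$ identifies equivariant sheaves with representations of $H_x$, and $\Gamma_c(X,\cF)=\ind_{H_x}^H\cF_x$.
\item[(S3)] For an algebraic action of $H$ on a variety, the orbits of $H$ on the $F$-points are locally closed.
\end{enumerate}

\section{Clifford theory for a triple}

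In this section we describe the step which will be iterated in the rest of the paper.

A \emph{triple} $t=(H,Z,\lambda)$ consists of an algebraic subgroup $H$ of $G$, a normal unipotent subgroup $Z$ of $H$, and an $H$-invariant form $\lambda\in\z^*$. Thus $[\h,\z]\subset\ker\lambda$. Let $\Rep(t)$ be the category of representations of $H$ on which $Z$ acts by $\psi_\lambda$. With $U$ the unipotent radical of $H$, put
$$\fc=\{X\in\fu\mid [X,\fu]\subset\z\},\qquad \fa=\{X\in\fc\mid\lambda([X,\fc])=0\}.$$
These are $H$-stable ideals containing $\z$, and $[\fa,\fa]\subset\ker\lambda$. Let $A=\exp\fa$, and let $X_t$ be the affine space of those $\mu\in\fa^*$ which extend $\lambda$. The stabilizer $H_\mu$ of $\mu\in X_t$ contains $A$, so we get a new triple
$$t_\mu=(H_\mu,A,\mu).$$
We call $t$ \emph{terminal} if $\fa=\z$. In that case $X_t$ is a point and $t_\mu=t$. Otherwise $\dim A>\dim Z$. We may therefore prove a statement about triples by proving it for terminal ones, and then deducing it for $t$ from the statement for all $t_\mu$. We call this induction on triples.

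\begin{lemma}\label{term}
If $t$ is terminal, then $[\fu,\fu]\subset\z$, and $\lambda([X,Y])$ is a symplectic form on $W=\fu/\z$.
\end{lemma}

\begin{proof}
The space $\fc'=\{Y\in\fu\mid\lambda([Y,\fc])=0\}$ is an ideal, and $\fc'\cap\fc=\fa=\z$. A nonzero ideal of the nilpotent Lie algebra $\fu/\z$ meets its center $\fc/\z$ non-trivially. Hence $\fc'=\z$. So $\fu/\z$ injects into the dual of $\fc/\z$, which forces $\fu=\fc$.
\end{proof}

The next proposition is a version of the Clifford theory of [BZ] and [Ro]; for semi-direct products, compare Propositions 1 and 2 of [DP].

\begin{proposition}\label{cliff}
Let $t$ be a triple, let $\mu\in X_t$, and let $V\in\Rep(t)$.
\begin{enumerate}
\item $V=\Gamma_c(X_t,\cF)$ for an $H$-equivariant sheaf $\cF$ whose stalk at any $\nu\in X_t$ is $V_{A,\nu}\in\Rep(t_\nu)$. In particular $V=0$ if all the $V_{A,\nu}$ vanish.
\item The functor $\ind_{H_\mu}^H$ is an equivalence of $\Rep(t_\mu)$ with the full subcategory of $\Rep(t)$ of objects whose stalks vanish outside the orbit $H\mu$. Its inverse is $V\mapsto V_{A,\mu}$.
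\item $\ind_{H_\mu}^H V_{A,\mu}$ is a subquotient of $V$.
\item If $V$ is irreducible, its nonzero stalks lie over a single orbit.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $A$ acts through $A/\exp(\ker\lambda)$, which the exponential identifies with the vector group $\fa/\ker\lambda$. Since $p$ is invertible in $C$, the Fourier transform makes $V$ a non-degenerate module over $\Sc((\fa/\ker\lambda)^*)$. The stalk at $\nu$ of the resulting sheaf is $V_{A,\nu}$, and this vanishes unless $\nu\in X_t$. In this way $\Rep(t)$ becomes the category of equivariant sheaves on $X_t$ for which $A$ acts on the stalk at each $\nu$ by $\psi_\nu$. This proves (1).

The orbit $H\mu$ is locally closed by (S3). So $\Gamma_c(H\mu,\cF)$ is a subquotient of $V$ by (S1), and sheaves whose stalks vanish outside $H\mu$ are the same as sheaves on $H\mu$. Now (2) and (3) follow from (S2).

Let $V$ be irreducible and let $O\subset X_t$ be open and $H$-stable. Then $\Gamma_c(O,\cF)$ is $0$ or $V$. Hence $O$ contains either all or none of the points with nonzero stalk. Two distinct orbits have distinct closures, since each orbit is open and dense in its closure. So some such $O$ contains exactly one of the two. This proves (4).
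\end{proof}

\section{Linear forms of unipotent type}

We next carry out the same step on coadjoint orbits. The two lemmas of this section are variants, suited to our triples, of results in Chapter I of [Du]. We include their proofs.

Following Duflo, $f\in\h^*$ is said to be of \emph{unipotent type} if:
\begin{enumerate}
\item[(U1)] $f$ vanishes on the Lie algebra of one, hence of every, Levi subgroup of $H(f)$;
\item[(U2)] there is a unipotent subalgebra $\n\subset\h$, normalized by $\h(f)$, such that $\n^f\subset\h(f)+\n$.
\end{enumerate}
For a triple $t=(H,Z,\lambda)$, let $\mathcal U(t)$ be the set of forms of unipotent type on $\h$ which extend $\lambda$.

\begin{lemma}\label{step}
Let $t$ be a triple, let $f\in\h^*$ extend $\mu\in X_t$, and put $H'=H_\mu$ and $f'=f|_{\h'}$.
\begin{enumerate}
\item $A$ acts transitively on the extensions of $f'$ to $\h$, and $H'(f')=H(f)A$. A Levi subgroup of $H(f)$ is a Levi subgroup of $H'(f')$.
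\item $f$ is of unipotent type if and only if $f'$ is.
\end{enumerate}
Consequently, restriction gives a bijection
$$H\backslash\mathcal U(t)\longrightarrow\coprod_{\mu\in H\backslash X_t}H_\mu\backslash\mathcal U(t_\mu).$$
\end{lemma}

\begin{proof}
We have $\h'=\fa^f$. For $X\in\fa$ and $k\geq2$, the image of $(\ad X)^k$ lies in $[\fa,\fa]\subset\ker\lambda$. Therefore
$$f\circ\Ad(\exp X)=f+f\circ\ad X .$$
As $X$ varies in $\fa$, the forms $f\circ\ad X$ fill the annihilator of $\fa^f$. Thus the $A$-orbit of $f$ is exactly the set of extensions of $f'$. As $H(f)\subset H'$, we get $H'(f')=H(f)A$. Since $A$ is normal and unipotent, (1) follows, and (U1) holds for $f$ if and only if it holds for $f'$.

For any subspace $\n$ of $\h$, put $\n'=(\n\cap\h')+\fa$. Since $\h'$ contains $\h(f)$ and $(\h')^f=\h(f)+\fa$, we have $(\n\cap\h')^f=\n^f+\fa$. Intersecting with $\fa^f=\h'$ gives
\begin{equation}\label{orth}
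(\n')^{f}=(\n^f\cap\h')+\fa .
\end{equation}
This space lies in $\h'$, so it is also $(\n')^{f'}$. If $\n$ satisfies (U2) for $f$, then $\n'$ is a unipotent subalgebra normalized by $\h'(f')=\h(f)+\fa$, and by \eqref{orth} it satisfies (U2) for $f'$. Conversely, let $\m$ satisfy (U2) for $f'$. Then
$$(\m+\fa)^f=\m^{f'}\subset\h(f)+\m+\fa,$$
so $\m+\fa$ satisfies (U2) for $f$.
\end{proof}

\begin{lemma}\label{last}
If $t$ is terminal, then $\mathcal U(t)$ is a single $H$-orbit. For $f\in\mathcal U(t)$ we have $H(f)=RZ$, where $R$ is a Levi subgroup of $H$.
\end{lemma}

\begin{proof}
Write $H=R\ltimes U$, and choose an $R$-invariant $u\in\fu^*$ extending $\lambda$. For $X\in\fu$ we have $u\circ\Ad(\exp X)=u+\lambda\circ\ad X$. So by Lemma \ref{term}, $U$ acts transitively on the extensions of $\lambda$ to $\fu$, with stabilizer $Z$. We may thus restrict attention to forms $f$ with $f|_\fu=u$.

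Define $e\in\fr$ by $f(Y)=\tr(eY)$ for $Y\in\fr$. We have $f([\fr,\fu])=0$ and $H(f)=R(e)Z$, where $R(e)$ is the centralizer of $e$. If $e=0$, then $f$ is of unipotent type, with $\n=\fu$ in (U2). It remains to prove the converse, so let $f$ be of unipotent type.

Let $e=e_s+e_n$ be the Jordan decomposition, and let $\mathfrak l$ be the Lie algebra of a Levi subgroup of $R(e)$. Both $e_s$ and $e_n$ are central in $\fr(e)$. Hence $e_s\in\mathfrak l$ and $\tr(e_n\mathfrak l)=0$. By (U1), $\tr(e_s\mathfrak l)=0$. The trace form is non-degenerate on $\mathfrak l$, so $e_s=0$ and $e$ is nilpotent.

Let $\n$ be as in (U2), and write $\n+\fu=\m\oplus\fu$ with $\m\subset\fr$. Then $\m$ is an ideal of $\fb=\fr(e)+\m$ made up of nilpotent matrices. Let $\perp$ refer to the trace form on $\fr$. We have $[e,\m]^\perp\subset\n^f\cap\fr\subset\fb$, and therefore
$$\m\subset\fb^\perp\subset[e,\m].$$
Since $\ad e$ is nilpotent, $\m=0$. Then $\fb^\perp=0$, so $e$ is a central nilpotent element of $\fr$. Hence $e=0$.
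\end{proof}

\section{Classification of irreducible representations}

Let $W$ be a symplectic space over $F$, possibly zero. Let $H(W)=W\times F$ be its Heisenberg group and $\Mp(W)$ the two-fold metaplectic cover of $\Sp(W)$. We recall the theorems of Stone--von Neumann and Weil, cf. [MVW] for $C=\C$ and [Tr] in general. There is an admissible representation $S$ of $H(W)$ such that $M\mapsto M\otimes S$ is an equivalence from vector spaces to representations of $H(W)$ with central character $\psi$. For a Lagrangian $L$, the $\psi$-twisted Jacquet module of $S$ for $L\times F$ has dimension one. Further, $S$ extends to a smooth representation of $\Mp(W)\ltimes H(W)$ which is \emph{genuine}, meaning that the non-trivial element of the kernel of the cover acts by $-1$.

Let $f\in\g^*$ be of unipotent type. Start from the triple $(G,1,0)$, and repeatedly replace $t$ by $t_\mu$, taking for $\mu$ the restriction of $f$. We arrive at a terminal triple $(B_f,Z_f,f|_{\z_f})$. Let $U_f$ be the unipotent radical of $B_f$, and let $W_f=\fu_f/\z_f$. Fix a Levi subgroup $R_f$ of $G(f)$. By Lemmas \ref{step} and \ref{last},
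$$B_f=R_f\ltimes U_f .$$
By Lemma \ref{term} and the Campbell--Hausdorff formula, $\exp X\mapsto(X+\z_f,f(X))$ is an $R_f$-equivariant homomorphism $U_f\to H(W_f)$. Let $\widetilde R_f$ be the pull-back of $\Mp(W_f)$ to $R_f$. Then $S$ gives a representation $\omega_f$ of $\widetilde R_f\ltimes U_f$.

For a genuine representation $\tau$ of $\widetilde R_f$ and a representation $V$ of $G$, put
$$\pi(f,\tau)=\ind_{B_f}^G(\tau\otimes\omega_f),\qquad D_f(V)=\Hom_{U_f}(\omega_f,V_{Z_f,f}).$$
The group $\widetilde R_f$ acts on $D_f(V)$, and the action is genuine. It is smooth because one vector generates $\omega_f$ under $U_f$. We call $D_f(V)$ the \emph{derivative} of $V$ at $f$. The functor $D_f$ is exact, and whether $D_f(V)$ vanishes depends only on the orbit of $f$.

\begin{theorem}\label{main}
Let $G$ be a linear algebraic group over $F$, and let $\Xi$ be a set of representatives for its orbits on the forms of unipotent type.
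\begin{enumerate}
\item A representation $V$ of $G$ with $D_f(V)=0$ for all $f\in\Xi$ is zero.
\item For $f\in\Xi$, the functor $\tau\mapsto\pi(f,\tau)$ is an equivalence from genuine representations of $\widetilde R_f$ to representations of $G$ whose derivatives at all other points of $\Xi$ vanish. Its inverse is $D_f$.
\item For all $V$ and $f$, the representation $\pi(f,D_f(V))$ is a subquotient of $V$.
\item The $\pi(f,\tau)$, for $f\in\Xi$ and $\tau$ running over the classes of irreducible genuine representations of $\widetilde R_f$, are irreducible and pairwise non-isomorphic. Every irreducible representation of $G$ is isomorphic to one of them.
\end{enumerate}
\end{theorem}

\begin{proof}
The construction above can be started from any triple $t$, for $f\in\mathcal U(t)$. We prove the theorem for $\Rep(t)$ and $H\backslash\mathcal U(t)$ by induction on triples. The triple $(G,1,0)$ gives the statement.

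Let $t$ be terminal. By Lemma \ref{last} there is one orbit, that of $f$ say, and $H=R_f\ltimes U$. If $\lambda\ne0$, the map $U\to H(W)$ is onto, with kernel $\exp(\ker\lambda)$. If $\lambda=0$, then $W=0$ and $U=Z$ acts trivially on the objects of $\Rep(t)$. In both cases evaluation $D_f(V)\otimes\omega_f\to V$ is an isomorphism of $H$-modules for $V\in\Rep(t)$, and $D_f(\tau\otimes\omega_f)=\tau$. All four assertions follow.

Now let $t$ be arbitrary. For $f\in\mathcal U(t)$, with $\mu$ and $f'$ as in Lemma \ref{step} and with $R_{f'}=R_f$, we have
$$D_f(V)=D_{f'}(V_{A,\mu}),\qquad \pi(f,\tau)=\ind_{H_\mu}^H\pi(f',\tau).$$
By Lemma \ref{step} and assertion (1) for $t_\nu$, the stalk $V_{A,\nu}$ vanishes exactly when the derivatives of $V$ at all forms in $\mathcal U(t)$ extending $\nu$ vanish. With Proposition \ref{cliff}(1), this gives (1).

For the same reason, the derivatives of $V$ vanish outside $Hf$ if and only if two conditions hold: the stalks of $V$ vanish outside $H\mu$, and the derivatives of $V_{A,\mu}$ vanish outside $H_\mu f'$. So (2) follows from Proposition \ref{cliff}(2) and assertion (2) for $t_\mu$. Since $\ind$ is exact, (3) follows from Proposition \ref{cliff}(3) and assertion (3) for $t_\mu$.

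The subcategories in (2) and in Proposition \ref{cliff}(2) are closed under subquotients. Hence both equivalences match irreducible representations with irreducible representations. This proves the first sentence of (4). If $V$ is irreducible, Proposition \ref{cliff} shows that $V=\ind_{H_\mu}^HV'$ with $V'$ irreducible in $\Rep(t_\mu)$. Assertion (4) for $t_\mu$ and Lemma \ref{step} finish the proof.
\end{proof}

\begin{corollary}
Let $V$ be any representation of $G$. An irreducible $\pi(f,\tau)$ is a subquotient of $V$ if and only if $\tau$ is a subquotient of $D_f(V)$. Moreover
$${\rm length}(V)=\sum_{f\in\Xi}{\rm length}\,D_f(V),$$
where both sides may be infinite.
\end{corollary}

\begin{proof}
The first assertion follows from (2), (3) and exactness. By (1), each step of a strictly increasing chain in $V$ contributes at least $1$ to the right hand side. By (2) and (4), an irreducible step contributes exactly $1$.
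\end{proof}

\begin{remark}
For $G=P_n$, the first step has $A=F^{n-1}$ and two orbits. The zero orbit gives a terminal triple with Levi subgroup $\GL_{n-1}(F)$, and the other orbit leads to $P_{n-1}$. So $\Xi$ has $n$ elements, all the $W_f$ are zero, and the $D_f$ are the derivatives of [BZ] up to normalization.
\end{remark}

\section{Derivatives as twisted Jacquet modules}

The derivatives were defined through one particular chain of subgroups. In this section we give a description which does not involve that chain.

Let $f\in\h^*$ be of unipotent type. By a \emph{polarization} of $f$ we mean a unipotent subgroup $N$ of $H$ such that:
\begin{enumerate}
\item[(P1)] $N$ contains the unipotent radical of $H(f)$;
\item[(P2)] $\n$ lies in a unipotent subalgebra $\m$ normalized by $\h(f)$;
\item[(P3)] $\n^f=\h(f)+\n$.
\end{enumerate}
By (P3), $\psi_f$ is a character of $N$. Polarizations exist: take for $\n$ the inverse image in $\fu_f$ of a Lagrangian of $W_f$. Indeed $\n$ contains all the successive ideals $\fa$, so $\n^f\subset\fb_f$, and the three conditions follow from Lemmas \ref{step} and \ref{last}.

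\begin{theorem}\label{pol}
Let $N$ be any polarization of a form $f\in\g^*$ of unipotent type. There is an isomorphism of vector spaces $V_{N,f}\cong D_f(V)$, functorial in $V$. In particular, an irreducible $V$ belongs to the orbit of $f$ if and only if $V_{N,f}\neq0$.
\end{theorem}

\begin{proof}
We argue by induction on triples, for $V\in\Rep(t)$ and $f\in\mathcal U(t)$. Since $Z$ is a normal unipotent subgroup of $H(f)$, it lies in $N$.

If $t$ is terminal, then $\h=\h(f)+\fu$. So $\m+\fu$ is a unipotent ideal of $\h$, and $\n\subset\fu$. By (P3), $\n/\z$ is a Lagrangian of $W$. Since $V=D_f(V)\otimes\omega_f$, the assertion follows.

In general, use the notation of Lemma \ref{step}. By part (1) of that lemma and \eqref{orth}, $N'=N_\mu A$ is a polarization of $f'$; for (P2) take $(\m\cap\h')+\fa$. We claim that
$$\fa\cap\n^f=\fa\cap\n .$$
Let $X\in\fa\cap\n^f$, and write $X=X_1+X_2$ with $X_1\in\h(f)$ and $X_2\in\n$. Then $X_1$ lies in $\h(f)\cap(\m+\fa)$, which is an ideal of $\h(f)$ made up of nilpotent matrices. By (P1), $X_1\in\n$. This proves the claim.

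Let $Y\subset X_t$ be the affine space of forms which agree with $\mu$ on $\fa\cap\n$. It is stable under $N$. By the claim, the orbit of $\mu$ under the algebraic group $N$ has the dimension of $Y$. Orbits of unipotent groups on affine varieties are closed, and unipotent groups have trivial first Galois cohomology. So $N$ is transitive on $Y$, on $F$-points as well. By Proposition \ref{cliff}(1) and (S2),
$$V_{N\cap A,f}=\Gamma_c(Y,\cF)=\ind_{N_\mu}^N V_{A,\mu}$$
as representations of $N$. The space $N_\mu\backslash N$ has an invariant measure with values in $\mathbb Z[1/p]$. Integration against it gives
$$V_{N,f}\cong (V_{A,\mu})_{N_\mu,f}=(V_{A,\mu})_{N',f'} .$$
By induction the last space is $D_{f'}(V_{A,\mu})=D_f(V)$.
\end{proof}

\begin{remark}
The passage from $N$ to $N'$ is an instance of the exchange of roots of Ginzburg, Rallis and Soudry [GRS].
\end{remark}

\section{A Bernstein--Zelevinsky filtration}

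We now assemble the subquotients $\pi(f,D_f(V))$ into finitely many continuous families.

A \emph{chain} of length $j$ is a sequence of triples $x=(t_0,\dots,t_j)$ with $t_0=(G,1,0)$, in which each term has the form $t_\mu$ for the preceding term $t$. We write $(H_x,Z_x,\lambda_x)$ for the last term. The group $G$ acts on chains, and the stabilizer of $x$ is $H_x$. Let $\Omega$ be the set of chains of length $\dim G$; their last terms are terminal. By Lemmas \ref{step} and \ref{last}, every $x\in\Omega$ arises from a form $f$ of unipotent type, and this identifies $G\backslash\Omega$ with $\Xi$.

\begin{theorem}\label{filt}
There is a partition of $\Omega$ into finitely many $G$-stable subsets $\Omega_1,\dots,\Omega_m$, each an $l$-space on which $G$ acts continuously, with the following property. Every representation $V$ of $G$ has a functorial filtration
$$0=V_0\subset V_1\subset\cdots\subset V_m=V,\qquad V_i/V_{i-1}=\Gamma_c(\Omega_i,\cF_i),$$
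where $\cF_i$ is a $G$-equivariant sheaf whose stalk at the chain of $f$ is $D_f(V)\otimes\omega_f$.
\end{theorem}

\begin{proof}
We prove by induction on $j$ the same statement for chains of length $j$, with stalk $V_{Z_x,\lambda_x}$ at $x$. We require in addition that $\h_x$, $\z_x$ and $\lambda_x$ vary continuously on each part, the first two as subbundles of the trivial bundle $\g$. For $j=0$ there is only one chain. For $j=\dim G$ we get the theorem, since $V_{Z_f,f}=D_f(V)\otimes\omega_f$.

Let $X$ be one of the parts for $j$, with its sheaf $\cF$. Given a $G$-equivariant continuous map of vector bundles on $X$, the sets where its rank is at least $k$ are open and $G$-stable. By (S1), we may refine the partition and the filtration so that the rank is constant on each part. This does not change the stalks, and the new partition does not depend on $V$. Apply this in turn to the maps
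$$\h_x\to\h_x^*,\qquad \fu_x\to\Hom(\fu_x,\g/\z_x),\qquad \fc_x\to\fc_x^*,$$
given by the trace form, by the bracket, and by $\lambda_x([\cdot,\cdot])$. Their kernels are $\fu_x$, $\fc_x$ and $\fa_x$. So we may assume that $\fa_x$ is a vector bundle on $X$. The chains of length $j+1$ over $X$ then form an affine bundle
$$X'=\{(x,\mu)\mid x\in X,\ \mu\in\fa_x^*,\ \mu|_{\z_x}=\lambda_x\},$$
which is an $l$-space with a continuous action of $G$.

We make $\Gamma_c(X,\cF)$ a module over $\Sc(X')$. Let $O\subset X$ be a compact open set over which $\fa_x$ has a continuous basis $e_1(x),\dots,e_d(x)$. For $y\in F^d$, put $g(y,x)=\exp\sum y_ie_i(x)\in A_x$. For $s\in\Gamma_c(O,\cF)$ and $x\in O$, define
$$(y\cdot s)(x)=g(y,x)\,s(x)=(g(y,x)s)(x).$$
The section $s$ is fixed by an open subgroup $K$ of $G$, and the coset $g(y,x)K$ is locally constant in $(y,x)$. Hence $y\cdot s$ is a section over $O$, and since $O$ is compact it equals $s$ for small $y$. The group $A_x$ acts on $\cF_x$ through the vector group $\fa_x/\ker\lambda_x$. So we have defined a smooth action of $F^d$, which commutes with $\Sc(O)$.

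By Fourier transform, $\Gamma_c(O,\cF)$ is a non-degenerate module over $\Sc(O\times(F^d)^*)$. Its stalk at $(x,\mu)$ is $(\cF_x)_{A_x,\mu}$. This is zero outside $X'$, and equals $V_{A_x,\mu}$ on $X'$. For a function $\phi$, the product $\phi s$ is the unique element whose image in each of these stalks is $\phi(x,\mu)$ times the image of $s$. This description does not involve the basis. Hence the module structures for different $O$ glue, and the resulting sheaf on $X'$ is $G$-equivariant.

Finally, $\h_{(x,\mu)}$ is the kernel of the map $\h_x\to\fa_x^*$ given by $\mu([\cdot,\cdot])$. One more refinement makes it vary continuously, which completes the induction.
\end{proof}

\section{Application to annihilators and unitary representations}

From now on $C=\C$. Let $\mathcal H(G)$ be the Hecke algebra of $G$ for a left Haar measure. We use the theorems of Jacquet and Bernstein for a finite central cover of a reductive group: its irreducible smooth representations are admissible, and the smooth vectors of an irreducible unitary representation form an irreducible representation, cf. [Be], [Li]. (Both statements pass from a normal subgroup of finite index to the whole group, so connectedness is not needed.)

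\begin{proposition}\label{rank}
For every irreducible representation $\pi$ of $G$, there is an $h\in\mathcal H(G)$ such that $\pi(h)$ has rank one.
\end{proposition}

\begin{proof}
We use induction on triples. Let $t$ be terminal, so that $\pi=\tau\otimes\omega_f$, and let $K\subset H$ be a compact open subgroup. The space $\omega_f^{K\cap U}$ is finite dimensional. So it is fixed pointwise by an open subgroup $K_1$ of $\widetilde R_f$ which maps into $K$. Then $\pi^K\subset\tau^{K_1}\otimes\omega_f^{K\cap U}$. Thus $\pi$ is admissible, and Burnside's theorem provides $h$.

In general, $\pi=\ind_{H_\mu}^H\pi'=\Gamma_c(X_t,\cF)$, and $\pi'(h')$ has rank one for some $h'\in\mathcal H(H_\mu)$. For $\Phi\in\Sc(H\times X_t)$, put
$$(T_\Phi s)(x)=\int_H\Phi(g,x)\,(gs)(x)\,dg .$$
Multiplication by a function in $\Sc(X_t)$ is the action of a compactly supported measure on $A$. Hence $T_\Phi\in\pi(\mathcal H(H))$.

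Choose a compact open neighborhood $O$ of $\mu$ in the orbit $H\mu$, and a continuous map $\sigma:O\to H$ with $\sigma(x)\mu=x$. Define a function on $H\times H\mu$ by
$$\Phi(\sigma(x)\,b\,\sigma(y)^{-1},x)=h'(b)\qquad(x,y\in O,\ b\in H_\mu),$$
and by zero elsewhere. It is locally constant with compact support. As the orbit is locally closed, it extends to an element of $\Sc(H\times X_t)$.

On the open set $H_\mu\sigma(O)^{-1}\cong H_\mu\times O$, the left Haar measure of $H$ has the form $db\,d\nu(y)$ for a nonzero positive measure $\nu$. Therefore $T_\Phi s$ vanishes outside $O$, and for $x\in O$,
$$(T_\Phi s)(x)=\sigma(x)\,\pi'(h')\int_O\sigma(y)^{-1}s(y)\,d\nu(y).$$
As $s$ varies, the integral takes every value in the space of $\pi'$. So $T_\Phi$ has rank one.
\end{proof}

\begin{theorem}\label{unit}
Let $G$ be a linear algebraic group over $F$.
\begin{enumerate}
\item Two irreducible representations of $G$ with the same annihilator in $\mathcal H(G)$ are isomorphic.
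\item The smooth contragredient of an irreducible representation has exactly one irreducible subrepresentation.
\item Completion is a bijection from the unitarizable classes in $\Irr(G)$ onto the unitary dual of $G$. An irreducible $\pi(f,\tau)$ is unitarizable if and only if $\tau\otimes\delta_f^{1/2}$ is, where $\delta_f=|\det\Ad_{\g/\fb_f}|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(\pi,V)$ be irreducible. By Proposition \ref{rank}, there is an $h$ with $\pi(h)v=\ell_0(v)v_0$, where $v_0$ and $\ell_0$ are nonzero. An endomorphism of $\pi$ preserves the line $\C v_0$, and so is a scalar.

The left ideal $\pi(\mathcal H(G))\pi(h)$ is isomorphic to $V$. Let $\pi_1$ be irreducible with the same annihilator, and pick $w$ with $\pi_1(h)w\ne0$. Acting on $w$ gives a nonzero map from this left ideal to $\pi_1$. This proves (1).

Let $\ell\neq0$ be a smooth linear form on $V$, and choose $g\in G$ with $\ell(gv_0)\neq0$. Then $\ell\circ\pi(g)\pi(h)$ is a nonzero multiple of $\ell_0$. So $\ell_0$ lies in every nonzero subrepresentation of the contragredient. This proves (2).

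Suppose that $\pi$ is unitarizable. By (2), its invariant inner product is unique up to a scalar. On the completion $\Pi$, the operator $\Pi(h)$ still has image $\C v_0$. A bounded operator commuting with $G$ preserves this line and so is a scalar. Thus $\Pi$ is irreducible. Any nonzero smooth subrepresentation of $\Pi$ is dense, hence is not killed by $h$, hence contains $V$. So $\Pi$ determines $\pi$.

Conversely, let $\Pi$ be an irreducible unitary representation of $G$. We recall Mackey's theorem [Mac] for a second countable locally compact group with a closed abelian normal subgroup, on whose dual all orbits are locally closed. It says that each irreducible unitary representation is unitarily induced from an irreducible one of the stabilizer of a character, on which the normal subgroup acts by that character. Apply this to $A/\exp(\ker\lambda)\subset H/\exp(\ker\lambda)$ at each step of a chain. At the last step apply the Stone--von Neumann theorem.

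We find that, for some $f$, the representation $\Pi$ is unitarily induced from the completion of the representation $\tau_0\otimes\omega_f$ of $B_f$, with $\tau_0$ irreducible and unitarizable. The compactly supported smooth functions in this induced representation include $\pi(f,\tau_0\otimes\delta_f^{-1/2})$. This proves surjectivity. The same inclusion shows that $\pi(f,\tau_0\otimes\delta_f^{-1/2})$ is unitarizable whenever $\tau_0$ is, and the criterion follows from Theorem \ref{main}(4).
\end{proof}

\section{Unit groups of finite dimensional algebras}

We end with a class of groups for which the reductive data in Theorem \ref{main} are completely known. Let $\mathcal A$ be a finite dimensional associative $F$-algebra with unit, and let $G=\mathcal A^\times$, so that $\g=\mathcal A$.

\begin{theorem}\label{alg}
For $G=\mathcal A^\times$ and $f$ of unipotent type, $R_f$ is a product of groups $\GL_{m_i}(D_i)$, where the $D_i$ are finite dimensional division algebras over $F$. The cover $\widetilde R_f$ has a genuine character. After choosing one for each $f\in\Xi$, we get a bijection
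$$\Irr(\mathcal A^\times)\cong\coprod_{f\in\Xi}\ \prod_i\Irr(\GL_{m_i}(D_i)).$$
\end{theorem}

\begin{proof}
The space $\g(f)=\{a\mid f(ab)=f(ba)\text{ for all }b\}$ is an associative subalgebra, and $G(f)$ is its group of units. By Wedderburn's theorem we may take $R_f=\mathcal B^\times$ for a semisimple subalgebra $\mathcal B=\prod\mathcal B_i$, with $\mathcal B_i$ central simple over a field $E_i$. This proves the first assertion.

Let $T$ be the center of $R_f$, and write $W_f=W_0\perp W_1$, where $W_0$ is the space of $T$-invariants. The Weil representation of an orthogonal sum is the tensor product of those of the summands. So it is enough to find a genuine character for each of the two covers of $R_f$ defined by $W_0$ and $W_1$.

A general element of the Lie algebra of $T$ acts on $W_1$ as an invertible semisimple operator. The group $R_f$ maps to its centralizer in $\Sp(W_1)$, which is a product of unitary and general linear groups over finite extensions of $F$. On these groups the metaplectic extension by $\C^\times$ splits, cf. [MVW], [Ku]. This gives a genuine character for $W_1$.

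The $R_f$-module $W_0$ is a subquotient of the centralizer of $\prod E_i$ in $\mathcal A$. That centralizer has the form $\prod\mathcal B_i\otimes_{E_i}\mathcal C_i$, where $\mathcal C_i$ commutes with $\mathcal B_i$. Let $\mathfrak s_i\subset\mathcal B_i$ be the space of elements of reduced trace zero. The nonzero $\mathfrak s_i$ are irreducible and pairwise non-isomorphic $R_f$-modules. Each has endomorphism ring $E_i$ and carries a non-degenerate invariant symmetric $E_i$-bilinear form $\beta_i$.

It follows that $W_0$ is the orthogonal sum of a trivial module and of modules $\mathfrak s_i\otimes_{E_i}M_i$. On the latter the form is $\tr_{E_i/F}(\beta_i\otimes\alpha_i)$, with $\alpha_i$ a symplectic form on $M_i$. Choosing Lagrangians in the $M_i$ and in the trivial summand gives an $R_f$-stable Lagrangian of $W_0$. The metaplectic extension by $\C^\times$ splits over the stabilizer of a Lagrangian, cf. [MVW]. This gives a genuine character for $W_0$.

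Twisting by a genuine character identifies the genuine representations of $\widetilde R_f$ with the representations of $R_f$. The bijection now follows from Theorem \ref{main}.
\end{proof}

\begin{remark}
That $F$ has characteristic zero was used for the exponential map, the trace form and the Levi decomposition. We make no claim about local fields of positive characteristic.
\end{remark}

\begin{thebibliography}{MVW}

\bibitem[AD]{AD} C. Andr\'e and J. Dias, \emph{Smooth representations of unit groups of split basic algebras over non-Archimedean local fields}, arXiv preprint (2019).

\bibitem[Be]{Be} J. Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. 8 (1974).

\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, \emph{Representations of the group $\GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[Bo]{Bo} M. Boyarchenko, \emph{Representations of unipotent groups over local fields and Gutkin's conjecture}, Math. Res. Lett. 18 (2011).

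\bibitem[DP]{DP} S. Dijols and D. Prasad, \emph{Symplectic models for unitary groups}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[Du]{Du} M. Duflo, \emph{Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques}, Acta Math. 149 (1982).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[Ku]{Ku} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[Li]{Li} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. II. Analyse harmonique locale}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Ma]{Ma} N. Matringe, \emph{Distinction for unipotent $p$-adic groups}, Bull. Iranian Math. Soc. 46 (2020).

\bibitem[Mac]{Mac} G. Mackey, \emph{Unitary representations of group extensions. I}, Acta Math. 99 (1958).

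\bibitem[Mk]{Mk} K. Maktouf, \emph{Harmonic analysis on $p$-adic unipotent groups}, arXiv:2610.40099.

\bibitem[Mo]{Mo} G. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956).

\bibitem[MVW]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem[Ro]{Ro} F. Rodier, \emph{D\'ecomposition spectrale des repr\'esentations lisses}, in Non-commutative harmonic analysis, Lecture Notes in Math. 587, Springer, 1977.

\bibitem[Tr]{Tr} J. Trias, \emph{Correspondance th\^eta locale $\ell$-modulaire I: groupe m\'etaplectique, repr\'esentation de Weil et $\Theta$-lift}, arXiv preprint (2020).

\bibitem[vD]{vD} G. van Dijk, \emph{Smooth and admissible representations of $p$-adic unipotent groups}, Compositio Math. 37 (1978).

\end{thebibliography}

\end{document}
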